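# The half-entropy conjecture for semiclassical measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Anantharaman–Nonnenmacher conjecture: on a closed Anosov manifold of any dimension, every semiclassical measure has entropy at least half the integrated sum of its positive Lyapunov exponents. The same bound holds in nonpositive curvature, for Weyl chamber flows, for quantized Anosov maps, and for quantized toral automorphisms, where it is sharp. The proof combines the Toeplitz description of quantum dynamics, in Zelditch's unitarized form, with the three lines theorem.

## 1. Introduction

Let $M$ be a closed smooth Riemannian manifold of dimension $d$. A *semiclassical measure* is a weak limit, as $h\to0$, of the distributions $a\mapsto\langle \mathrm{Op}_h(a)\psi_h,\psi_h\rangle$, where $-h^2\Delta\psi_h=\psi_h$ and $\|\psi_h\|=1$. It is a probability measure on $S^*M$ invariant under the geodesic flow.

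For an invariant measure $\mu$, let $h_{KS}(\mu)$ be the entropy of the time-one map. Put
$$\Lambda(\mu)=\int\sum_i\lambda_i^+\,d\mu ,$$
where the $\lambda_i$ are the Lyapunov exponents, with multiplicity. Ruelle's inequality says that $h_{KS}(\mu)\le\Lambda(\mu)$. In negative curvature, quantum unique ergodicity predicts equality. Anantharaman and Nonnenmacher [A, AN] conjectured that if the geodesic flow is Anosov, then every semiclassical measure satisfies
$$h_{KS}(\mu)\ \ge\ \tfrac12\,\Lambda(\mu). \tag{1}$$

### Previous results

Let $\lambda_{\max}$ be the maximal expansion rate.

* Anantharaman [A] proved that $h_{KS}(\mu)>0$ on Anosov manifolds.
* Anantharaman and Nonnenmacher [AN] proved (1) in constant negative curvature. With Koch [AKN] they proved $h_{KS}(\mu)\ge\Lambda(\mu)-\frac{d-1}{2}\lambda_{\max}$ on all Anosov manifolds. This lower bound can be negative.
* Rivière [R1, R2] proved (1) for Anosov surfaces and nonpositively curved surfaces.
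* The lower bound $\sum_i(\lambda_i-\lambda_{\max}/2)^+$ is due to Anantharaman and Silberman [AS] for locally symmetric spaces, and to Rivière [R3] for toral automorphisms. It gives (1) only when all positive exponents are equal.

See [N1, N2] for surveys, including the complementary results on the support of $\mu$.

### New results

**Theorem 1.** *Let $M$ be a closed smooth Riemannian manifold of any dimension. Suppose that one of the following holds:*

*(a) the geodesic flow is Anosov;*

*(b) $M$ has nonpositive curvature or, more generally, no focal points;*

*(c) $M$ has no conjugate points and its Green bundles are continuous.*

*Then every semiclassical measure satisfies (1). The same is true for limits of normalized quasimodes with $\|(h^2\Delta+1)\psi_h\|=o(h/|\log h|)$.*

For example, take a complex hyperbolic manifold of complex dimension $k\geq2$, with curvature in $[-4,-1]$. The previous lower bound was $1$, and Theorem 1 gives $k$, which is half the topological entropy.

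**Theorem 2.** *Inequality (1) holds for the semiclassical measures of eigenvectors of:*

*(a) a Toeplitz quantization of an Anosov symplectomorphism of a compact Kähler manifold;*

*(b) the quantization of any toral automorphism in $\mathrm{Sp}(2d,\mathbb Z)$.*

The bound for maps was conjectured in [AKN, N1]. The examples of [FND] and [K] attain equality, so the constant $\frac12$ in Theorem 2 is optimal. The next theorem settles the version of the conjecture stated in [AS].

**Theorem 3.** *Let $M=\Gamma\backslash \mathsf G/\mathsf K$ be a closed locally symmetric manifold of noncompact type. Let $\mu$ be a semiclassical measure of joint eigenfunctions of the invariant differential operators, in a regular direction in the sense of [AS]. For every $Z$ in the Cartan subspace $\mathfrak a$, the entropy of $\mu$ under $\exp Z$ is at least $\frac12\sum_\alpha m_\alpha\,\alpha(Z)^+$. The sum is over the restricted roots, with multiplicities $m_\alpha$.*

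We do not settle the question for manifolds without conjugate points whose Green bundles are discontinuous.

### Method

Zelditch [Z] quantizes a contact transformation by compressing it with the Szegő projector and correcting it by a scalar symbol. His key observation is that unitarity forces this symbol to be the reciprocal of the overlap of two Gaussian vacua. If the differential of the underlying symplectic map is $g$, that overlap has modulus
$$2^{d/2}J(g)^{-1/2},\qquad J(g)=\det(1+g^*g)^{1/2}. \tag{2}$$
See [Z, (3.10) and Proposition 5.3.8]; the linear case goes back to Daubechies. The exponent in (2) becomes the $\frac12$ in (1).

We insert the Toeplitz operator with symbol $e^{\zeta b}$ once every $m$ steps of the quantum evolution. For imaginary $\zeta$ the resulting product is a contraction. For $\operatorname{Re}\zeta=1$ we take absolute values of kernels and use (2) to bound the product by a topological pressure, uniformly in $\operatorname{Im}\zeta$. The derivative at $\zeta=0$ measures $\int b\,d\mu$. The three lines theorem and the variational principle then give (1). Observables at distant times never need to commute, so we can work at any multiple of the Ehrenfest time. This removes $\lambda_{\max}$ from the bound.

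Several ingredients have antecedents. Dispersive and pressure estimates at such times come from [A, NZ, S]. Interpolation underlies the entropic uncertainty principle used in [AN], and differentiation at the unitary boundary of a strip is used in [SBT] to prove trace inequalities. The half-Jacobian weight also appears in the prequantum transfer operator of [FT].

## 2. A general theorem

Let $X$ be a complete Riemannian manifold of dimension $2d$ with polynomial volume growth, and let $\chi$ be a $C^\infty$ diffeomorphism of $X$. Let $E:X\to\mathbb R$ be smooth, proper and $\chi$-invariant. If $X$ is compact, take $E=0$. The sets
$$Y_0=\{|E|\le1\},\qquad Y=\{|E|\le 2\}$$
are compact and invariant. Our dynamical hypothesis is:

**(S)** There are subspaces $W_x\subset T_xX$, for $x\in Y$, with $d\chi\,W_x=W_{\chi x}$, and a nondecreasing sequence $\theta(k)\ge1$ with $\log\theta(k)=o(k)$, such that for all $x\in Y$ and $k\ge0$,
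$$\|d\chi^{-k}|_{W_x}\|\le\theta(k),\qquad \|d\chi^k:T_xX/W_x\to T_{\chi^kx}X/W_{\chi^kx}\|\le\theta(k).$$

For each $h$ in a sequence tending to $0$, let $U$ be a unitary operator on a Hilbert space $\mathcal H$. Let $(e_x)_{x\in X}$ be vectors in $\mathcal H$ such that
$$T:\mathcal H\to L^2(X),\qquad T\psi(x)=\langle\psi,e_x\rangle,$$
is an isometry. The operator $TU^mT^*$ has kernel $K_m(x',x)=\langle U^me_x,e_{x'}\rangle$.

Put $J_m(x)=J(d\chi^m(x))$. Let $\rho_m(x,x')$ be the distance in $X\times X$ from $(x,x')$ to the graph of $\chi^m$. We assume the following for each fixed $m\ge0$, uniformly in $x\in Y$ and $x'\in X$.

**(Q1)** For every $k$,
$$h^d|K_m(x',x)|\le C_{m,k}\big(1+h^{-1/2}\operatorname{dist}(\chi^mx,x')\big)^{-k}.$$

**(Q2)** With a constant $C_0$ independent of $m$,
$$h^d|K_m(x',x)|\le C_0\,J_m(x)^{-1/2}e^{-\rho_m(x,x')^2/4h}+o(1)\qquad(h\to0).$$

**Theorem 4.** *Assume (S), (Q1) and (Q2). Let $\psi_h$ be unit vectors such that*
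$$\sup_{k\ge0}\|1_{X\setminus Y_0}TU^k\psi_h\|=O(h^\infty). \tag{3}$$
*Let $N_h$ be integers with $N_h/|\log h|\to\infty$. Then every weak limit $\mu$ of*
$$\mu_h=\frac1{N_h}\sum_{k=0}^{N_h-1}|TU^k\psi_h|^2\,dx$$
*is a $\chi$-invariant probability measure on $Y_0$ that satisfies (1).*

The vectors $\psi_h$ need not be eigenvectors of $U$. If they are, then $\mu_h=|T\psi_h|^2dx$.

### Conventions and two preliminary bounds

Until the end of Section 4, fix an integer $m\ge1$, a number $R>0$ and a real function $\varphi\in C(Y)$. Put
$$F=\chi^m,\qquad n=\lfloor R|\log h|\rfloor .$$
We take $h$ small depending on these data. Constants $C$ may depend on $m,R,\varphi$. Constants $C_*$ do not. Neither depends on $h$.

Write $d\chi^k=\begin{pmatrix}A_k&B_k\\0&D_k\end{pmatrix}$ with respect to $W\oplus W^\perp$. By (S), $\|A_k^{-1}\|$ and $\|D_k\|$ are at most $\theta(k)$. The chain rule gives
$$A_{k+1}^{-1}B_{k+1}=A_k^{-1}B_k+A_{k+1}^{-1}(B_1\circ\chi^k)D_k .$$
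Therefore
$$1,\ \|A_m^{-1}\|,\ \|D_m\|,\ \|A_m^{-1}B_m\|\ \le\ \Theta_m:=C_*m\,\theta(m)^2,\qquad\log\Theta_m=o(m). \tag{4}$$

Next, note that $\rho_m(x,x')\le\operatorname{dist}(Fx,x')$, and that $\min(a+\varepsilon,a')\le a+\sqrt{\varepsilon a'}$ for nonnegative numbers. Combine (Q2) with (Q1) for $k=4d+2$. Since $J_m$ is bounded on $Y$, we obtain for small $h$
$$|K_m(x',x)|\le C_*h^{-d}J_m(x)^{-1/2}\big(1+h^{-1/2}\rho_m(x,x')\big)^{-2d-1},\qquad x\in Y. \tag{5}$$

## 3. The integral over pseudo-orbits

A *chain* is a sequence $(x_0,\dots,x_n)$ with $x_0\in Y_0$ and $\operatorname{dist}(Fx_j,x_{j+1})\le h^{0.45}$ for $j<n$. The function $E$ changes by $O(nh^{0.45})=o(1)$ along a chain, so chains stay in $Y$.

**Lemma 5 (shadowing).** *For every chain there is $z\in Y$ with $\operatorname{dist}(F^jz,x_j)\le h^{0.4}$ for $0\le j\le n$.*

*Proof.* Consider an orbit segment $z_j=F^jz$ in $Y$, where $0\le j\le k\le n$, and put $g_j=dF(z_j)$. The linear system
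$$w_{j+1}-g_jw_j=r_j\qquad(0\le j<k)$$
can be solved as follows. First solve for the $W^\perp$ components forwards, starting from zero at time $0$. Then solve for the $W$ components backwards, starting from zero at time $k$. By (S), this defines a linear solution operator $w=\mathcal Rr$ whose norm for the supremum norms satisfies
$$\|\mathcal R\|\le Cn^2\theta(mn)^2\le h^{-0.01}.$$

We show by induction on $k$ that $x_0,\dots,x_k$ is shadowed within $h^{0.4}$. The case $k=0$ is trivial. Suppose that the orbit of $z$ shadows the chain up to time $k-1$. Then $v_j=\exp_{z_j}^{-1}x_j$ satisfies $|v_j|\le Ch^{0.4}$ for $j\le k$. Write
$$\exp_{z_{j+1}}^{-1}F(\exp_{z_j}w)=g_jw+Q_j(w),\qquad\|dQ_j(w)\|\le C|w| .$$
The errors $r_j=v_{j+1}-g_jv_j-Q_j(v_j)$ are $O(h^{0.45})$. On the ball $\|w\|_\infty\le h^{0.42}$, consider the map
$$w\mapsto\mathcal R\big(Q(v+w)-Q(v)-r\big).$$
Its Lipschitz constant is $O(h^{0.39})$, and its value at $0$ is $O(h^{0.44})$. So it has a fixed point $w$.

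The points $\exp_{z_j}(v_j+w_j)$, for $j\le k$, form a true orbit within $Ch^{0.42}\le h^{0.4}$ of the chain. This orbit starts near $Y_0$, so it lies in $Y$. All constants are independent of $k$. ∎

Put $d_n(x,y)=\max_{0\le j\le n}\operatorname{dist}(F^jx,F^jy)$ and $\varphi_n=\sum_{j<n}\varphi\circ F^j$. Let $P(\varphi)$ be the topological pressure of $\varphi$ for $F|_Y$. In the next lemma, $n\ge1$ is arbitrary.

**Lemma 6 (covering).** *For every $n\geq1$ and $0<\delta<1$ there is a finite set $\Sigma\subset Y$ that is $\delta$-dense in $Y$ for $d_n$ and satisfies*
$$\sum_{z\in\Sigma}e^{\varphi_n(z)}\le C\delta^{-2d}e^{n(P(\varphi)+3)}, \tag{6}$$
*with $C$ independent of $n$ and $\delta$. Moreover, every $F$-invariant probability measure $\nu$ on $Y$ satisfies*
$$h_{KS}(\nu,F)=\inf_{\varphi\in C(Y)}\Big(P(\varphi)-\int\varphi\,d\nu\Big). \tag{7}$$

*Proof.* Write $\|\sigma\|_r=\max_{1\le i\le r}\sup\|d^i\sigma\|$, and let $I=[0,1]^{2d}$. We use Yomdin's lemma [Y, G] in the following standard form.

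> Let $\sigma:I\to\mathbb R^{2d}$ satisfy $\|\sigma\|_r\le1$. Let $f$ be an $\mathbb R^{2d}$-valued map on a ball containing $\sigma(I)$, with $\|f\|_r\le L$ and $L\ge1$. Then $\{t:|f(\sigma(t))|\le1\}$ is covered by the images of at most $C_{r,d}L^{2d/r}$ maps $\tau:I\to I$ such that $\|\tau\|_1\le1$ and $\|f\circ\sigma\circ\tau\|_r\le1$.

We iterate it as in Buzzi [B]. Fix $\varepsilon>0$, and let $L\ge1$ bound $\|dF\|$ on $Y$. Choose $r$, and then an integer $p$, such that $C_{r,d}(2L^p)^{2d/r}\le e^{\varepsilon p}$. For $x\in Y$ put
$$f_i(w)=r_0^{-1}\exp_{F^{p(i+1)}x}^{-1}F^p\big(\exp_{F^{pi}x}(r_0w)\big).$$
If $r_0$ is small, then $\|f_i\|_r\le2L^p$ on the ball of radius $2+\sqrt{2d}$, uniformly in $x$ and $i$.

Cover the unit ball by unit cubes and apply Yomdin's lemma successively to $f_0,f_1,\dots$. At each step, discard the maps whose current image misses the unit ball. The remaining images then lie in the domain of the next $f_i$. The reparametrizations $\tau$ are $1$-Lipschitz, so the Lipschitz bounds from earlier steps persist.

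After $\lfloor n/p\rfloor$ steps, the ball $\{y\in Y:d_n(x,y)\le r_0\}$ is covered by the images of at most $Ce^{\varepsilon n}$ maps $\sigma:I\to X$ for which every $F^j\circ\sigma$, $j\le n$, is $C$-Lipschitz. Subdividing $I$ gives:

(∗) Every $d_n$-ball of radius $r_0$ in $Y$ is a union of at most $C\delta^{-2d}e^{\varepsilon n}$ sets of $d_n$-diameter at most $\delta$.

Take $\varepsilon=1$, and take $r_0$ so small that $\varphi$ varies by at most $1$ over distances at most $r_0$. Let $\Sigma_0\subset Y$ be a maximal $r_0$-separated set for $d_n$. The definition of pressure gives $\sum_{\Sigma_0}e^{\varphi_n}\le Ce^{n(P(\varphi)+1)}$. Apply (∗) to the balls centred on $\Sigma_0$ and choose one point in each nonempty piece. This proves (6).

Since $\varepsilon$ is arbitrary, (∗) also shows that $F|_Y$ is asymptotically entropy expansive and has finite topological entropy. Its entropy function is therefore upper semicontinuous [M]. For such systems, (7) is [W, Theorem 9.12]. ∎

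**Lemma 7.** *Let $b=\varphi+\frac12\log J_m$. Then*
$$\mathcal Z:=\int_{\text{chains}}\ \prod_{j=0}^{n-1}e^{b(x_j)}|K_m(x_{j+1},x_j)|\ dx_0\cdots dx_n\ \le\ Ce^{n(P(\varphi)+c_m)},$$
*where $c_m=2d\log\Theta_m+C_*$. In particular, $c_m=o(m)$, and $c_m$ does not depend on $\varphi$ or $R$.*

*Proof.* Take $\Sigma$ from Lemma 6 with $\delta=h^{0.4}$. By Lemma 5, every chain stays within $2h^{0.4}$ of an orbit $z_j=F^jz$ with $z\in\Sigma$. Fix such a $z$ and write
$$x_j=\exp_{z_j}(\sqrt h\,v_j),\qquad|v_j|\le2h^{-0.1}.$$
For small $h$ we have $dx_j\le2h^d\,dv_j$ and $\varphi(x_j)\le\varphi(z_j)+1$.

Let $t_j$ be the distance from $(v_j,v_{j+1})$ to the graph of $dF(z_j)$. In normal coordinates, on a ball of radius $O(h^{0.4})$, the graph of $F$ lies within $O(h^{0.8})$ of its tangent space. Hence
$$h^{-1/2}\rho_m(x_j,x_{j+1})=t_j+O(h^{0.3}).$$
By (5), the chains near this orbit contribute at most
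$$C_*^n\,h^d\,e^{\varphi_n(z)}\int_{\max|v_j|\le2h^{-0.1}}\ \prod_{j=0}^{n-1}(1+t_j)^{-2d-1}\,dv_0\cdots dv_n. \tag{8}$$

Write $v_j=(u_j,s_j)\in W\oplus W^\perp$, and let $A,B,D$ be the blocks of $dF(z_j)$. Define
$$\ell_j=\big(u_j+A^{-1}Bs_j-A^{-1}u_{j+1},\ \ s_{j+1}-Ds_j\big).$$
This linear function of $(v_j,v_{j+1})$ vanishes on the graph of $dF(z_j)$. By (4), its norm is at most $5\Theta_m$. Thus $|\ell_j|\le5\Theta_mt_j$.

The change of variables
$$(v_0,\dots,v_n)\mapsto(s_0,u_n,\ell_0,\dots,\ell_{n-1})$$
preserves volume. Indeed, it is triangular with identity diagonal blocks when the variables are ordered as $s_0,\dots,s_n,u_n,\dots,u_0$.

The pair $(s_0,u_n)$ ranges over a set of volume at most $C_*h^{-0.2d}$. Each $\ell_j$ contributes at most
$$\int_{\mathbb R^{2d}}\big(1+|\ell|/(5\Theta_m)\big)^{-2d-1}d\ell=C_*\Theta_m^{2d}.$$
So (8) is at most $h^{0.8d}(C_*\Theta_m^{2d})^ne^{\varphi_n(z)}$. Now sum over $\Sigma$ using (6), where $\delta^{-2d}=h^{-0.8d}$. ∎

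## 4. Proof of Theorem 4

**Invariance.** By (3), $\mu$ is a probability measure on $Y_0$. Let $V_1=TUT^*$ and $a\in C_c^\infty(X)$. By (Q1) and Schur's test,
$$\|(aV_1-V_1(a\circ\chi))1_Y\|=O(\sqrt h).$$
Together with (3), this gives $\int a|TU^{k+1}\psi_h|^2=\int(a\circ\chi)|TU^k\psi_h|^2+o(1)$, uniformly in $k$. So $\mu$ is invariant.

**Interpolation.** Let $b$ be as in Lemma 7, extended by zero outside $Y$. Fix $k\ge0$; all estimates below are uniform in $k$. Put
$$V=TU^mT^*,\qquad\Psi_j=TU^{k+mj}\psi_h .$$
Then $\|V\|\le1$, $V\Psi_j=\Psi_{j+1}$ and $V^*\Psi_{j+1}=\Psi_j$. The function
$$f(\zeta)=\big\langle(Ve^{\zeta b})^n\Psi_0,\Psi_n\big\rangle$$
is entire and bounded on the strip $0\le\operatorname{Re}\zeta\le1$. It satisfies $f(0)=1$ and $|f(iy)|\le1$ for real $y$. Moreover,
$$f'(0)=\sum_{j=0}^{n-1}\langle V^{n-j}bV^j\Psi_0,\Psi_n\rangle=\sum_{j=0}^{n-1}\int b\,|\Psi_j|^2dx .$$
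By the three lines theorem, $|f(t)|\le\big(\sup_y|f(1+iy)|\big)^t$ for $0\le t\le1$. Take logarithms, divide by $t$ and let $t\downarrow0$. This gives
$$\sum_{j=0}^{n-1}\int b\,|\Psi_j|^2dx\le\log\sup_{y\in\mathbb R}|f(1+iy)|. \tag{9}$$

**The line $\operatorname{Re}\zeta=1$.** Let $V'$ be the operator whose kernel is $K_m(x',x)$ restricted to the set where $x\in Y$ and $\operatorname{dist}(Fx,x')\le h^{0.45}$. By (Q1) and polynomial volume growth, $V1_Y-V'$ has Hilbert–Schmidt norm $O(h^\infty)$. In particular, $\|V'\|\le2$.

Put $\Psi'=1_{Y_0}\Psi_0$. Since chains stay in $Y$, each function $(V'e^{\zeta b})^j\Psi'$ with $j\le n$ is supported in $Y$. Hence
$$(Ve^{\zeta b})^n\Psi'-(V'e^{\zeta b})^n\Psi'=\sum_{j=0}^{n-1}(Ve^{\zeta b})^{n-1-j}(V1_Y-V')e^{\zeta b}(V'e^{\zeta b})^j\Psi'.$$
This is $O(h^\infty)$, because $n(2e^{\|b\|_\infty})^n$ is bounded by a fixed power of $1/h$. For the same reason, (3) lets us replace $\Psi_0$ by $\Psi'$. Thus
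$$f(\zeta)=\langle(V'e^{\zeta b})^n\Psi',\Psi_n\rangle+O(h^\infty),$$
uniformly on $\operatorname{Re}\zeta=1$.

The last inner product is an integral over chains. For $x\in Y$ we have $|\Psi_j(x)|^2\le K_0(x,x)\le Ch^{-d}$. Take absolute values inside the integral and apply Lemma 7:
$$|f(1+iy)|\le Ch^{-d}\mathcal Z+O(h^\infty)\le Ch^{-d}e^{n(P(\varphi)+c_m)}. \tag{10}$$
The remainder is absorbed because the right side is bounded below by a fixed power of $h$.

**Passing to the limit.** By (9) and (10),
$$\frac1n\sum_{j=0}^{n-1}\int b\,|TU^{k+mj}\psi_h|^2dx\le P(\varphi)+c_m+\frac{d|\log h|+C}{n}.$$
Average over $0\le k<N_h$. The left side becomes $\int b\,d\mu_h+O(n/N_h)$. Letting $h\to0$, we get
$$\int\varphi\,d\mu+\frac12\int\log J_m\,d\mu\le P(\varphi)+c_m+\frac dR .$$
Now let $R\to\infty$ and take the infimum over $\varphi$. By (7),
$$m\,h_{KS}(\mu,\chi)=h_{KS}(\mu,F)\ge\frac12\int\log J_m\,d\mu-c_m .$$

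If $g$ has singular values $s_i$, then $J(g)\ge\prod_i\max(1,s_i)=\max_l\|\wedge^lg\|$. By the theorems of Kingman and Oseledets, $\int\log J_m\,d\mu\ge m\Lambda(\mu)$. Divide by $m$ and let $m\to\infty$. Since $c_m=o(m)$, this proves (1). ∎

## 5. Proofs of Theorems 1–3

It remains to check the hypotheses of Theorem 4. For a linear map $g$ between Euclidean spaces of dimension $2d$, put $q_g(v)^2=\min_w(|w|^2+|v-gw|^2)$. Completing the square gives
$$\int e^{-c(|w|^2+|v-gw|^2)}dw=(\pi/c)^dJ(g)^{-1}e^{-c\,q_g(v)^2}. \tag{11}$$

Now let $g$ be symplectic, with metaplectic operator $\mathcal M(g)$. Let $\gamma$ be the normalized standard Gaussian in $L^2(\mathbb R^d)$, and let $\gamma_v$ be its phase space translate by $v$. The Wigner function of $\gamma$ is $\pi^{-d}e^{-|w|^2}$. Moyal's identity and (11) give the following extension of (2):
$$|\langle\mathcal M(g)\gamma,\gamma_v\rangle|=2^{d/2}J(g)^{-1/2}e^{-q_g(v)^2/2}. \tag{12}$$

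Once (Q1) is known, it suffices to check (Q2) at the points
$$x'=\exp_{\chi^mx}(\sqrt h\,v),\qquad v\text{ in an arbitrary fixed ball}. \tag{13}$$
At these points $h^{-1/2}\rho_m(x,x')=q_g(v)+o(1)$, where $g=d\chi^m(x)$.

### 5.1. Quantized maps: proof of Theorem 2

**(a)** Let $X$ be a compact Kähler manifold with prequantum line bundle $\mathcal L$. Put $h=1/N$ and $\mathcal H=H^0(X,\mathcal L^N)$, and let $\Pi$ be the orthogonal projection onto $\mathcal H$. Suppose that $\chi$ lifts to a connection-preserving unitary automorphism $\tilde\chi$ of $\mathcal L$. Following [Z], a Toeplitz quantization of $\chi$ is a unitary operator on $\mathcal H$ of the form
$$U=\Pi\,\tilde\chi\,\sigma\,\Pi+O(h^\infty),$$
where $\sigma$ is a classical symbol of order zero. Let $T$ be the inclusion of $\mathcal H$ in $L^2(X,\mathcal L^N)$, identified with $L^2(X)$ by a measurable unit frame.

The Bergman kernel satisfies the uniform estimates [MM]
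$$h^d|\Pi(x',x)|\le C_k\big(1+h^{-1/2}\operatorname{dist}(x,x')\big)^{-k},$$
$$(2\pi h)^d|\Pi(x',x)|=e^{-\operatorname{dist}(x,x')^2/4h}+o(1).$$
The first gives (Q1) by composing kernels.

By the symbol calculus of [BG], $U^m=\Pi\tilde\chi^m\sigma_m\Pi+o(1)$ in operator norm, for a smooth function $\sigma_m$. The error has kernel $o(h^{-d})$, because $\|e_x\|^2=O(h^{-d})$. Since $U^m$ is unitary, Zelditch's formula [Z, (3.9)–(3.10)] and (2) give
$$|\sigma_m|=2^{-d/2}J_m^{1/2}.$$
At the points (13), dominated convergence now yields
$$\begin{aligned}h^d|K_m(x',x)|&\le h^d\int|\Pi(x',\chi^my)|\,|\sigma_m(y)|\,|\Pi(y,x)|\,dy+o(1)\\&=(2\pi)^{-2d}\,2^{-d/2}J_m(x)^{1/2}\int e^{-(|w|^2+|v-gw|^2)/4}dw+o(1).\end{aligned}$$
By (11), this is (Q2), with $C_0$ depending only on $d$. Since $\chi$ is Anosov, (S) holds with $W$ the unstable bundle and $\theta$ constant.

**(b)** On $\mathbb T^{2d}$, take $h=1/(2\pi N)$. Let $e_x$ be $(2\pi h)^{-d/2}$ times the periodized Gaussian coherent state at $x$. Then $T$ is an isometry [BD].

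The kernel $(2\pi h)^dK_m$ is a sum over $\mathbb Z^{2d}$ of Euclidean overlaps with coefficients of modulus one. For fixed $m$, all terms except the nearest one have total size $O(h^\infty)$. So (12) gives (Q1) and (Q2).

Let $W$ be the sum of the generalized eigenspaces for eigenvalues of modulus greater than one. By the Jordan normal form, (S) holds with $\theta$ polynomial.

In both cases $X$ is compact, so (3) is vacuous and Theorem 4 applies. ∎

### 5.2. Wave packets on a manifold

Let $X=T^*M$ with the Sasaki metric. Let $\hat H$ be a self-adjoint, compactly microlocalized semiclassical pseudodifferential operator with classical symbol. Put $U=e^{-i\hat H/h}$, and let $\chi$ be the time-one Hamiltonian map of the principal symbol. We verify (Q1) and (Q2) on any compact set of points $x$.

Let $\kappa$ be a real cutoff equal to $1$ near $0$ and supported below the injectivity radius. Let $j(q,y)$ be the Jacobian of $\exp_q$ at $\exp_q^{-1}y$. For $x=(q,\xi)$ define
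$$e_x(y)=(2\pi h)^{-d/2}\,\nu_h(y)^{-1/2}\,a_h(q,y)\,e^{i\xi(\exp_q^{-1}y)/h},$$
where
$$a_h(q,y)=\kappa(\operatorname{dist}(q,y))\,e^{-\operatorname{dist}(q,y)^2/2h},\qquad\nu_h(y)=\int_Ma_h(q,y)^2j(q,y)\,dq.$$
Plancherel's theorem in $\xi$, followed by integration in $q$, shows that $T$ is an isometry. We have $\nu_h=(\pi h)^{d/2}(1+O(h))$ in $C^\infty$. This is a standard FBI transform, and the weak limits of $|T\psi_h|^2dx$ are the usual semiclassical measures. The projection $TT^*$ plays the role of $\Pi$.

We use the fixed-time propagation theorem for coherent states [CR, PU]. Let $\chi^mx=(q_1,\xi_1)$ and $g=d\chi^m(x)$. In normal coordinates $w$ at $q_1$, the theorem states that
$$(2\pi h)^{d/2}U^me_x=\kappa(|w|)\,h^{-d/4}\beta_h(w/\sqrt h)\,e^{i\xi_1\cdot w/h}+O(h^\infty)_{C^\infty}.$$
Here $\beta_h$ is bounded in Schwartz space and equals a unimodular multiple of $\mathcal M(g)\gamma$ up to $O(\sqrt h)$. The estimates are uniform for $x$ in compact sets.

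Pair this with $e_{x'}$, where $x'=(q',\xi')$. The amplitudes give rapid decay in $\operatorname{dist}(q_1,q')/\sqrt h$. Integration by parts in normal coordinates at $q'$ gives rapid decay in the difference of momenta divided by $\sqrt h$. This proves (Q1).

In normal coordinates at $q_1$ we have $\exp_{q'}^{-1}w=w-q'+O((|w|+|q'|)^3)$, and the Sasaki metric at $(q_1,\xi_1)$ is the Euclidean one. So at the points (13), the rescaled profile of $(2\pi h)^{d/2}e_{x'}$ equals $\gamma_v$ up to a phase and an error $o(1)$ in $L^2$. By (12),
$$(2\pi h)^d|K_m(x',x)|=2^{d/2}J_m(x)^{-1/2}e^{-q_g(v)^2/2}+o(1).$$
This proves (Q2).

### 5.3. Proof of Theorem 1

Take $\hat H=f_0(-h^2\Delta)$, where $f_0\in C_c^\infty(\mathbb R)$ is real and $f_0(s)=s/2$ on $[\frac12,2]$. Put $E=8(|\xi|^2-1)$. Near $Y$, the map $\chi$ is the time-one geodesic flow.

Suppose that $\|(h^2\Delta+1)\psi_h\|\le\varepsilon_hh/|\log h|$, where $0<\varepsilon_h\to0$. Project $\psi_h$ onto the spectral window $[1-h,1+h]$ of $-h^2\Delta$ and normalize. This changes $\psi_h$ by $o(1)$.

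All the vectors $U^k\psi_h$ now lie in that window. They are fixed by a pseudodifferential cutoff microsupported in the interior of $Y_0$, so (3) holds. Moreover,
$$\|U^k\psi_h-e^{-ik/2h}\psi_h\|\le k\varepsilon_h/|\log h| .$$
With $N_h=\lceil\varepsilon_h^{-1/2}|\log h|\rceil$, the measures $\mu_h$ therefore have the same limits as $|T\psi_h|^2dx$.

It remains to verify (S). We extend bundles from $S^*M$ to $Y$ by fibre dilation.

**(a)** Take $W$ to be the unstable bundle. The stable, flow and radial directions span a continuous invariant complement, on which $\|d\chi^k\|\le C(1+k)$. This gives (S).

**(b), (c)** Let $W$ be the sum of the unstable Green bundle and the flow direction. It is an invariant Lagrangian subbundle. The symplectic form identifies $TX/W$ isometrically with $W^*$. Under this identification, $d\chi^k$ on the quotient is the transpose of $d\chi^{-k}|_W$. So only the first bound in (S) needs proof.

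If there are no focal points, an unstable Jacobi field $\mathcal J$ has nondecreasing length and satisfies $|\mathcal J'|\le C|\mathcal J|$ [E]. Hence $\|d\chi^{-k}|_W\|\le C$, which settles (b).

In case (c), the functions $a_k(x)=\log\|d\chi^{-k}|_{W_x}\|$ are continuous and form a subadditive sequence over $\chi^{-1}$. The semi-uniform subadditive ergodic theorem [SS] gives
$$\lim_k\frac1k\max_Ya_k=\sup_{\nu\text{ ergodic}}\ \lim_k\frac1k\int a_k\,d\nu .$$
For every invariant measure, the unstable Green bundle lies almost everywhere in the sum of the Oseledets spaces with nonnegative exponents [FM]. So the right side is at most zero, and (S) follows.

Theorem 4 now gives (1). ∎

### 5.4. Proof of Theorem 3

We use the following facts from [AS, §1]. Let $\mathsf M$ be the centralizer of $\mathfrak a$ in $\mathsf K$. Near the joint energy level of a regular parameter $\lambda_\infty$, the space $T^*M$ is the product of $\Gamma\backslash\mathsf G/\mathsf M$ with a neighbourhood of $\lambda_\infty$ in $\mathfrak a^*$. An invariant polynomial Hamiltonian $H$ generates the flow
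$$(g,\lambda)\mapsto\big(g\exp(t\,dH(\lambda)),\lambda\big),$$
and $H$ can be chosen with $dH(\lambda_\infty)=Z$.

Quantize $H$ by a self-adjoint invariant differential operator. Let $\hat H$ be its product with a real compactly supported function of $-h^2\Delta$ equal to $1$ near the energy level. The joint eigenfunctions are eigenvectors of $U=e^{-i\hat H/h}$, and §5.2 gives (Q1) and (Q2).

Let $H_1,\dots,H_r$ generate the invariant Hamiltonians. Take $E$ to be a large multiple of $\sum_i(H_i-H_i(\lambda_\infty))^2$, so that $Y$ lies in the neighbourhood above. By ellipticity, the joint eigenfunctions are microlocalized on $\{E=0\}$. This gives (3).

In a left-invariant frame, $d\chi^k$ multiplies the root space $\mathfrak g_\alpha$ by $e^{-k\alpha(dH(\lambda))}$, and it acts on $\mathfrak a\oplus\mathfrak a^*$ by a shear of size $O(k)$. So (S) holds with
$$W=\bigoplus_{\alpha(dH(\lambda))<0}\mathfrak g_\alpha,\qquad\theta(k)=C(1+k).$$
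The root system is symmetric, so $\Lambda(\mu)=\sum_\alpha m_\alpha\alpha(Z)^+$. Theorem 4 completes the proof. ∎

## References

[A] N. Anantharaman, *Entropy and the localization of eigenfunctions*, Ann. of Math. 168 (2008).

[AKN] N. Anantharaman, H. Koch, S. Nonnenmacher, *Entropy of eigenfunctions*, arXiv:0704.1564.

[AN] N. Anantharaman, S. Nonnenmacher, *Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold*, Ann. Inst. Fourier 57 (2007).

[AS] N. Anantharaman, L. Silberman, *A Haar component for quantum limits on locally symmetric spaces*, Israel J. Math. 195 (2013).

[B] J. Buzzi, *Intrinsic ergodicity of smooth interval maps*, Israel J. Math. 100 (1997).

[BD] A. Bouzouina, S. De Bièvre, *Equipartition of the eigenfunctions of quantized ergodic maps on the torus*, Comm. Math. Phys. 178 (1996).

[BG] L. Boutet de Monvel, V. Guillemin, *The Spectral Theory of Toeplitz Operators*, Princeton, 1981.

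[CR] M. Combescure, D. Robert, *Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow*, Asymptot. Anal. 14 (1997).

[E] P. Eberlein, *When is a geodesic flow of Anosov type? I*, J. Differential Geom. 8 (1973).

[FM] A. Freire, R. Mañé, *On the entropy of the geodesic flow in manifolds without conjugate points*, Invent. Math. 69 (1982).

[FND] F. Faure, S. Nonnenmacher, S. De Bièvre, *Scarred eigenstates for quantum cat maps of minimal periods*, Comm. Math. Phys. 239 (2003).

[FT] F. Faure, M. Tsujii, *Prequantum transfer operator for symplectic Anosov diffeomorphism*, Astérisque 375 (2015).

[G] M. Gromov, *Entropy, homology and semialgebraic geometry*, Astérisque 145–146 (1987).

[K] D. Kelmer, *Arithmetic quantum unique ergodicity for symplectic linear maps of the multidimensional torus*, Ann. of Math. 171 (2010).

[M] M. Misiurewicz, *Topological conditional entropy*, Studia Math. 55 (1976).

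[MM] X. Ma, G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Birkhäuser, 2007.

[N1] S. Nonnenmacher, *Entropy of chaotic eigenstates*, arXiv:1004.4964.

[N2] S. Nonnenmacher, *Quantum ergodicity and semiclassical measures: mathematical results*, arXiv:2606.12098.

[NZ] S. Nonnenmacher, M. Zworski, *Quantum decay rates in chaotic scattering*, Acta Math. 203 (2009).

[PU] T. Paul, A. Uribe, *On the pointwise behavior of semi-classical measures*, Comm. Math. Phys. 175 (1996).

[R1] G. Rivière, *Entropy of semiclassical measures in dimension 2*, Duke Math. J. 155 (2010).

[R2] G. Rivière, *Entropy of semiclassical measures for nonpositively curved surfaces*, arXiv:0911.1840.

[R3] G. Rivière, *Entropy of quantum limits for symplectic linear maps of the multidimensional torus*, arXiv:1003.5061.

[S] E. Schenck, *Energy decay for the damped wave equation under a pressure condition*, Comm. Math. Phys. 300 (2010).

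[SBT] D. Sutter, M. Berta, M. Tomamichel, *Multivariate trace inequalities*, Comm. Math. Phys. 352 (2017).

[SS] R. Sturman, J. Stark, *Semi-uniform ergodic theorems and applications to forced systems*, Nonlinearity 13 (2000).

[W] P. Walters, *An Introduction to Ergodic Theory*, Springer, 1982.

[Y] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).

[Z] S. Zelditch, *Index and dynamics of quantized contact transformations*, Ann. Inst. Fourier 47 (1997).
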